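\documentclass[11pt]{amsart}
\usepackage[margin=1.15in]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}
\renewcommand{\thetheorem}{\Alph{theorem}}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}

\newcommand{\N}{\mathfrak N}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\CH}{\mathbf H^2_{\mathbb C}}
\newcommand{\hh}{\mathsf h}
\newcommand{\cB}{\mathcal B}
\newcommand{\cO}{\mathcal O}
\newcommand{\cS}{\mathcal S}
\newcommand{\cY}{\mathcal Y}
\newcommand{\cZ}{\mathcal Z}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\title[A surface group with full limit set]{A Complex Hyperbolic Surface Group whose Limit Set is the Whole Sphere}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

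\begin{abstract}
We construct a discrete and faithful representation of the fundamental group of a closed surface in $PU(2,1)$ whose limit set is the entire three-sphere. We do the same for a finitely generated free group.

The construction starts from an explicit virtually free-by-cyclic subgroup of a Picard modular group. Chains of copies of this group give free-by-cyclic groups supported near any prescribed graph. We adjoin to the fibre a complex reflection whose mirror ends at a limit point. The symbolic address of that point steers an infinite thread, and we choose it so that the thread fills the domain of discontinuity.
\end{abstract}
\maketitle

\section{Introduction}

Let $G=PU(2,1)$, acting on the complex hyperbolic plane $\CH$ and on its boundary $S^3$. The ideal triangle groups of Goldman and Parker \cite{GP} were introduced to find out how far the theory of quasi-Fuchsian groups extends to $G$. Their discreteness is proved by finding an open subset of $S^3$ that the group moves off itself \cite{S-Ann,GoP1}. In real hyperbolic three-space there are also doubly degenerate surface groups, for which no such set exists \cite{CT}. Kapovich \cite[Problem 10.7]{K2} asks for a geometrically infinite surface group in $G$. We show that the most extreme kind occurs.

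\begin{theorem}\label{thm:A}
There is a closed orientable surface of genus at least two whose fundamental group has a discrete and faithful representation in $PU(2,1)$ with limit set $S^3$.
\end{theorem}

The quotient is thus a complete complex hyperbolic $4$-manifold that is homotopy equivalent to a closed surface and equal to its own convex core. For free groups, a single reflection can remove the whole domain of discontinuity.

\begin{theorem}\label{thm:B}
There are a finitely generated discrete free group $N<PU(2,1)$ with nonempty domain of discontinuity and a complex reflection $\sigma$ of order two such that $\langle N,\sigma\rangle\cong N*\Z/2$ is discrete with limit set $S^3$. In particular, the free group $N*\sigma N\sigma$ has limit set $S^3$.
\end{theorem}

Our groups contain parabolic elements. We do not estimate the genus, and we do not know whether they are limits of convex cocompact groups.

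\subsection{Idea of the proof}
The first step is the following result. A set is \emph{precisely invariant} under a subgroup if the subgroup preserves it and all other elements move it off itself.

\begin{theorem}\label{thm:C}
Let $K<G$ be a Schottky group and $\phi\colon K\to\Z$ a surjection. Let $W\subset\Omega(K)/K$ be a handlebody whose fundamental group maps isomorphically onto $K$, and let $\widetilde W\subset S^3$ be its preimage. Then $K$ lies in a discrete group $E$ such that
\begin{enumerate}
\item $\Omega(K)\setminus\operatorname{int}\widetilde W$ lies in $\Omega(E)$ and is precisely invariant under $K$;
\item $\Omega(E)$ is connected;
\item $\phi$ extends to $E$ with finitely generated free kernel $N$.
\end{enumerate}
\end{theorem}

The finitely generated group $N$ contains the infinitely generated Schottky group $K_0=K\cap N$. We picture $K_0$ as a row of cells indexed by $\Z$. Let $\sigma$ be the reflection in a chain through two limit points of $K$. This chain passes through every cell, in a position governed by the addresses of the two points. If we reflect once in each cell on the way to the next, the cells form a thread whose turns we can prescribe. So the single element $\sigma$ carries infinitely many instructions. We use them to send the thread into every open set that is still available. A necklace of reflections closes the free group up to a surface group.

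\subsection{Relation to earlier work}
The proofs of the Goldman--Parker conjecture in \cite{S-Ann,GoP1}, and the extensions in \cite{GoP2,GoP3}, determine the discrete embeddings in explicit families. Our criterion is a ping-pong argument of the same kind as their trapping criterion, but we arrange that no room is left over. Closed surface groups in $G$ with various Toledo invariants, and with parabolic elements, were constructed in \cite{GKL,Bel}. These are geometrically finite. The finitely generated geometrically infinite groups discussed in \cite{K1,K2} are normal subgroups of lattices and are not finitely presentable.

Several tools are borrowed. Combining deep finite-index subgroups is an idea used, among others, by Baker and Cooper \cite{BC}. The fibring argument follows Brown \cite{Br}. Lemma~\ref{lem:conn} is a standard use of $L^2$ harmonic forms on K\"ahler manifolds; compare \cite{NR}. Complexes of real ideal triangles, and walls obtained by projecting to a real plane, appear in the work of Will \cite{W}. Necklaces of reflections along curves in $S^3$ appear in \cite{DG}.

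\subsection*{Organisation}
Section~\ref{sec:setup} fixes coordinates and proves three general lemmas. Section~\ref{sec:criterion} gives the filling criterion. Section~\ref{sec:picard} constructs the subgroup of the Picard group, and Section~\ref{sec:network} proves Theorem~\ref{thm:C}. Section~\ref{sec:thread} constructs the thread. Section~\ref{sec:final} proves Theorems~\ref{thm:A} and~\ref{thm:B}.

\section{Heisenberg coordinates and chains of frames}\label{sec:setup}

\subsection{Conventions}
See \cite{G} for background. We use the model $\CH=\{(z,w):\Re w>|z|^2\}$, with lifts $(w,z,1)$. Its boundary is $\N\cup\{\infty\}$, where $\N$ is the Heisenberg group. For $a=(z_a,w_a)\in\N$ put
\begin{gather*}
T_a(z,w)=(z+z_a,\;w+2\bar z_az+w_a),\qquad f_a(z,w)=w-2\bar z_az+\bar w_a,\\
\delta_r(z,w)=(rz,r^2w),\qquad \iota(z,w)=(-z/w,1/w).
\end{gather*}
The Cygan distance from $a$ is $|f_a|^{1/2}\ge|z-z_a|$. The \emph{real axis} is $\{(x,x^2):x\in\R\}$. We write $d$ for a spherical metric on $S^3$, and $\Lambda(\Gamma)$ and $\Omega(\Gamma)$ for the limit set and the domain of discontinuity. An element of $G$, regarded as a coordinate system, is a \emph{frame}.

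We use the Klein--Maskit theorems \cite[Ch.~VII]{Maskit} for closed topological balls in the domain of discontinuity; their proofs are unchanged in this setting. If such a ball embeds in $\Omega(\Gamma)/\Gamma$, we may take the free product with a group for which its exterior embeds, and the quotient is the connected sum. Two balls with disjoint orbits, precisely invariant under finite subgroups, may be paired by an element that conjugates these subgroups. The result is an HNN extension, and the quotient is obtained by removing the balls and gluing. Both operations preserve convex cocompactness.

We also use \emph{stability} \cite{GW}. Representations near a convex cocompact one are faithful and convex cocompact. A compact subset of the domain of discontinuity remains in it, and meets its translates only for a fixed finite set of group elements.

\begin{lemma}\label{lem:frames}
Let $\Gamma$ be discrete, let $\xi,\eta\in\Omega(\Gamma)$, let $c>0$, and let $\Lambda_0\subset S^3$ contain two points. The frames $g$ with $g\Lambda_0\subset\Lambda(\Gamma)$ and $d(g^{-1}\xi,g^{-1}\eta)\ge c$ form a relatively compact set.
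\end{lemma}
\begin{proof}
The image of a base point under $g$ lies within bounded distance both of the geodesic $\xi\eta$ and of the convex hull of $\Lambda(\Gamma)$. Such points form a bounded set.
\end{proof}

\begin{lemma}\label{lem:conn}
Let $\Gamma$ be discrete, torsion-free and nonelementary. If the $1$-neighbourhood of its convex core has finite volume, then $\Omega(\Gamma)$ is connected.
\end{lemma}
\begin{proof}
Suppose $\Omega_0\ne\Omega(\Gamma)$ is a component, with stabiliser $\Gamma_0$. Let $U$ be the corresponding component of the complement of the convex hull. Define $\chi$ to be the minimum of $1$ and the distance to the hull on $U$, and $0$ elsewhere. It descends to a function of finite energy on $\CH/\Gamma_0$. Write $d\chi=\alpha+\lim d\varphi_j$ in $L^2$, with $\alpha$ harmonic and $\varphi_j$ compactly supported. The metric is complete and K\"ahler, so $\alpha^{1,0}$ is holomorphic.

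In the ball model, near a point of $\Omega_0$, square integrability implies $\int|\alpha|^2(1-|x|^2)^{-1}<\infty$ for the Euclidean norm and volume. A cut-off argument then shows that the extension of $\alpha^{1,0}$ by zero across the sphere is weakly holomorphic. Hence $\alpha=0$, and $\chi-\varphi_j$ converges locally to a constant up to normalisation.

On a cone of geodesic rays ending in a small open subset of $\Omega(\Gamma)$, exponential growth of volume gives $\int\varphi_j^2\le C\int|d\varphi_j|^2$. Take one such cone on which $\chi=1$ and one on which $\chi=0$. Then $\varphi_j\to0$ on both, a contradiction.
\end{proof}

\subsection{Steering}
Let $\tau$ be a positive translation along the real axis, and let $\cS\subset\N$ be compact. Choose $\mu$ such that the ranges of $\Re z$ on $\cS$ and on $\tau^j\cS$ lie in disjoint intervals for $|j|\ge\mu$. Let $V$ be a neighbourhood of $\tau$ in $G$. A \emph{$V$-chain} is a sequence of frames with $g_j^{-1}g_{j+1}\in V$. Its \emph{supports} are the sets $g_j\cS$. It is \emph{separated} if supports whose indices differ by at least $\mu$ are disjoint.

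Fix $\kappa<1$ close to $1$. The \emph{taper} $g(\tau\delta_\kappa)^j$, $j\ge0$, is a separated $V$-chain. In the frame $g$ its supports converge to a point of the real axis, the \emph{tip}, and have smaller $\Re z$ than the tip. Reverse tapers are defined with $\tau^{-1}$.

\begin{lemma}\label{lem:steer}
Let $\gamma$ be a smooth embedded Legendrian arc or loop in a spherical CR manifold. Every neighbourhood of $\gamma$ contains the supports of a separated $V$-chain following $\gamma$, which closes up if $\gamma$ is a loop.

If $\gamma$ starts at the tip of a taper, continues its axis, and otherwise misses its supports, the chain may continue an arbitrarily long initial part of that taper. At the other end it may join a reverse taper in the same way, or finish with a new taper.
\end{lemma}
\begin{proof}
Normalise $\tau$ to have length one. In a Heisenberg chart parametrise $\gamma$ by arclength. Let $g(s,r)$ be the similarity of ratio $r$ taking the origin and the real direction to $\gamma(s)$ and its tangent. Since $\gamma$ is Legendrian,
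\[
g(s,r)^{-1}g(s+r,r)\longrightarrow\tau\qquad(r\to0),
\]
uniformly in $s$. A change of chart alters these frames, at matching scales, by elements tending to $1$.

Follow the given taper until its scale is very small, and then use these frames with slowly varying scale. The scale and the last step can be matched to the data at the other end by distributing the discrepancy over many steps. On short subarcs and in the tapers, separation follows from the monotonicity of the coordinate along the arc. For distant points it follows because $\gamma$ is embedded.
\end{proof}

Any arc can be approximated uniformly by an embedded Legendrian arc, so the lemma lets us follow arbitrary paths.

\section{The filling criterion}\label{sec:criterion}

\begin{thm}\label{thm:crit}
Let $\Gamma_1,\Gamma_2<G$ contain a nonelementary discrete group $C$ with infinite index. Let $\Omega(C)=\cO\sqcup\cZ$ be a $C$-invariant partition with $\cO$ open, and write $\cZ^\circ$ for the interior of $\cZ$. Let $N\le\Gamma_1$ be finitely generated, nonelementary, not conjugate into $C$, and normalised by an element $t\in G$. Assume:
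\begin{enumerate}
\item[\textup{(F1)}] $n\cO\cap\cO=\emptyset$ for $n\in\Gamma_1\setminus C$, and $\Gamma_1\cO$ is dense in $S^3$;
\item[\textup{(F2)}] $s\cZ\cap\cZ=\emptyset$ for $s\in\Gamma_2\setminus C$, and $\Gamma_2\cZ^\circ$ is dense in $S^3$;
\item[\textup{(F3)}] there is $c>0$ such that for all $s\in\Gamma_2\setminus C$, $x\in\cZ$ and $y\in s\cZ$, some $g\in C\langle t\rangle\cup sC\langle t\rangle$ satisfies $d(g^{-1}x,g^{-1}y)\ge c$.
\end{enumerate}
Then $F=\Gamma_1*_C\Gamma_2$ embeds discretely in $G$, with limit set $S^3$.
\end{thm}
\begin{proof}
The closures of $\cO$ and $\cZ$ contain $\Lambda(C)$, so $n\cO\subset\cZ^\circ$ and $s\cZ^\circ\subset\cO$. A reduced word of odd length moves $\cO$ or $\cZ^\circ$ off itself. A reduced word of even length, or its inverse, maps $\cZ^\circ$ into a single translate $n\cO$, whereas $\cZ^\circ$ contains two different such translates. Thus elements of $F\setminus C$ stay away from the identity. This proves faithfulness and discreteness.

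Suppose $\Omega(F)\ne\emptyset$. By Baire's theorem there is $\xi\in\Omega(F)$ whose whole orbit lies in both $\Gamma_1\cO$ and $\Gamma_2\cZ^\circ$. Applying the two density statements alternately gives an infinite reduced word, with initial segments $f_k=s_1n_1\cdots s_kn_k$, such that $f_k^{-1}\xi\in s_{k+1}\cZ^\circ$. Take $\eta\in\Gamma_2\xi$ in a translate of $\cZ^\circ$ other than $s_1\cZ^\circ$. Then $f_k^{-1}\eta\in\cZ$ for all $k\ge1$.

By (F3) there are frames $g_k\in f_kC\langle t\rangle\cup f_ks_{k+1}C\langle t\rangle$ in which $\xi$ and $\eta$ are at distance at least $c$. We have $g_kNg_k^{-1}\le F$, so by Lemma~\ref{lem:frames} a subsequence of $g_k$ converges. As $F$ is discrete and $N$ is finitely generated, $g_kNg_k^{-1}$ is eventually constant along it. But this group fixes exactly one vertex of the Bass--Serre tree, namely $f_k\Gamma_1$ or $f_{k+1}\Gamma_1$, and these vertices tend to infinity.
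\end{proof}

\section{A subgroup of the Picard group}\label{sec:picard}

\subsection{The lattice of balls}
Put
\[
X=T_{(1,1)},\quad Y=T_{(i,1)},\quad Q=XY^{-1},\quad P=[X,Y],\quad \psi=\Re z+\Im z.
\]
The group $\langle X,Y,\iota\rangle$ lies in $SL_3(\Z[i])$, and $(\iota X)^3=(\iota Y)^3=1$. Identify $\langle X,Y\rangle$ with its orbit of the origin. These \emph{lattice points} are the points $(z,|z|^2+iv)$ with $z\in\Z[i]$ and $v\equiv2\Re z\Im z\pmod 4$. Two are \emph{neighbours} if they differ by right multiplication by $X^{\pm1}$ or $Y^{\pm1}$. The level sets of $\psi$ are \emph{rows}. The group $A=\langle Q,P\rangle\cong\Z^2$ is simply transitive on each row.

For $v=g\infty$ with $g\in\langle X,Y,\iota\rangle$, let $\hh_v(x)$ be the modulus of the Hermitian product of $x$ with $g(1,0,0)$, scaled so that $\hh_\infty=1$. Inequalities between these heights are invariant under the group. Put $B_v=\{\hh_v<1\}$. For a lattice point, $\hh_v=|f_v|$.

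\begin{lemma}\label{lem:overlap}
Let $u\ne u'$ be lattice points that are not neighbours. If $\overline B_u$ meets $\overline B_{u'}$, they have a common neighbour $c$, and $\overline B_u\cap\overline B_{u'}\subset B_c$. If the steps from $c$ to $u$ and $u'$ are perpendicular, then
\begin{equation}\label{eq:corner}
\min(\hh_c,\hh_\infty)<\max(\hh_u,\hh_{u'}).
\end{equation}
\end{lemma}
\begin{proof}
The Cygan distance of the centres is at most $2$. This leaves the points two steps apart, and the vertical difference $(0,\pm4i)$, for which the closed balls are disjoint. Put $c$ at the origin. For opposite steps, $f_u+f_{u'}=2(w+1)$, so the intersection is the origin. For $u=(1,1)$ and $u'=(i,1)$ we have $if_u+f_{u'}=(1+i)(w+1)$. Hence
\[
2(|w|^2+1)\le(|f_u|+|f_{u'}|)^2.
\]
If \eqref{eq:corner} failed, equality would force $w=\pm i$, $z=0$ and $|f_u|=1$. But then $|f_u|=\sqrt2$.
\end{proof}

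\subsection{The group and its staircases}
Put $Q_j=X^jQX^{-j}\in A$ and
\[
s_1=X\iota X^{-1},\quad s_2=X^2\iota X^{-2},\quad \ell=s_2s_1=X^3\iota,\qquad H=\langle A,s_1,s_2\rangle.
\]
The element $Y^j\iota Y^{-j}$ is the conjugate of $s_j$ by $(Q_{j-1}\cdots Q_0)^{-1}$. So the identity $(Y^2\iota Y^{-2})(Y\iota Y^{-1})=Y^3\iota$ reads
\begin{equation}\label{eq:rel}
Q_2\cdot s_2Q_1s_2\cdot\ell Q_0\ell^{-1}=1.
\end{equation}
The \emph{strip points}, in rows $0,1,2,3$, are the $A$-orbits of $\ell^{-1}\infty$, $s_1\infty$, $s_2\infty$, $\ell\infty$. The points of rows $-1$ and $4$ are \emph{outer}.

Let $p$ be the outer point $X^4$. It is fixed by
\[
\gamma:=(Q_3\ell Q_{-1}\ell^{-1})^{-1}=(X^4\iota)\,Q\,(X^4\iota)^{-1}.
\]
Its \emph{staircase} consists of the points $p_{2k}=\gamma^k\infty$ and $p_{2k+1}=\gamma^k\ell\infty$. In the frame $X^4\iota$ these are the lattice points $Q^k$ and $Q^kX$. The points $p_{\pm1}$ are the neighbours of $p$ in row $3$.

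The $H$-translates of this staircase that contain $\infty$ are one for each outer point. We index each so that $p_0=\infty$. The half-turn $z\mapsto3-z$ normalises $H$ and exchanges the two outer rows, so we compute only in row $4$. The balls $B_{p_k}$ with $|k|\ge2$ are called \emph{small}. The strip balls and the small balls are called \emph{basic}.

Translate $p$ to the origin. Then $B_{p_k}$ is a Cygan ball whose centre $c_k$ is at distance from the origin equal to its radius $r_k$. Direct calculation gives
\begin{equation}\label{eq:small}
\begin{gathered}
c_2=\bigl(-\tfrac12,\tfrac{1+i}4\bigr),\quad r_2=8^{-1/4};\qquad
c_3=\bigl(\tfrac{-2+i}5,\tfrac15\bigr),\quad r_3=5^{-1/2};\\
\psi(c_4)=-\tfrac15,\quad r_4=80^{-1/4};\qquad \psi(c_k)<0,\quad r_k\le13^{-1/2}\quad(k\ge5).
\end{gathered}
\end{equation}
The symmetry $(z,w)\mapsto(i\bar z,\bar w)$ exchanges $k$ and $-k$. By \eqref{eq:corner}, applied at $p$, and by the triangle inequality,
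\begin{equation}\label{eq:inside}
\overline B_{p_{\pm2}}\subset B_p\cup B_{p_{\pm1}},\qquad \overline B_{p_k}\subset B_p\quad(|k|\ge3).
\end{equation}

\begin{lemma}\label{lem:stair}
Let $p$ be outer and $x\in B_p$. If $x$ lies in a basic ball that does not belong to the staircase of $p$, then $x\in B_{p_1}\cup B_{p_{-1}}$.
\end{lemma}
\begin{proof}
For a strip ball this follows from Lemma~\ref{lem:overlap}. By \eqref{eq:inside}, the remaining case is that $x$ lies in a small ball of another outer point $p'$ and in $B_{p'}$. Then $p$ and $p'$ have a common neighbour whose ball contains $x$. If it is in row $3$, we are done.

If it is in row $5$, we show that the small balls of either point miss the unit ball of the other. By symmetry put $p=0$ and $p'=(-1+i,2+2i)$. The values of $f_{c_k}(p')$ for $k=2,-2,3,-3$ are
\[
\tfrac{5+11i}4,\qquad\tfrac{13+13i}4,\qquad\tfrac{5+12i}5,\qquad\tfrac{17+12i}5.
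\]
All have modulus at least $2.6>(1+r_2)^2$. For $|k|\ge4$ we have $1+2r_k<1.67<8^{1/4}$, and $8^{1/4}$ is the distance from $p$ to $p'$.
\end{proof}

\begin{prop}\label{prop:H}
\begin{enumerate}
\item $H$ is the quotient of $A*\langle s_1\rangle*\langle s_2\rangle$ by \eqref{eq:rel}, and $A$ is the stabiliser of $\infty$. Outside the basic balls, $\hh_v\ge1$ for all $v\in H\infty$.
\item Every bounded neighbourhood of the convex core of $H$ has finite volume.
\item For some $\epsilon>0$, every finite limit point satisfies $-\sqrt2+\epsilon<\psi<3+\sqrt2-\epsilon$.
\end{enumerate}
\end{prop}
\begin{proof}
(1) Let $\widehat H$ be the abstractly presented group. Form the $\widehat H$-invariant connected graph on $\widehat H/A$ in which the base vertex is joined to the cosets defining the strip points, and any two vertices of a staircase are joined. Neighbouring strip points are joined. For steps $X$ this follows from $\ell=s_2s_1$, and for steps $Y$ from \eqref{eq:rel}.

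Fix a generic $x\in\CH$, and give each vertex the height of its image in $S^3$. These heights form a discrete set. We claim that the lower neighbours of a vertex span a connected or empty subgraph. At the base vertex they correspond to the basic balls containing $x$. Two such strip points are neighbours, or have a lower common neighbour in the strip, or lie in one staircase, by Lemma~\ref{lem:overlap}. By \eqref{eq:inside} and Lemma~\ref{lem:stair}, the remaining ones are joined to lower strip points, unless all lower neighbours lie in one staircase. This proves the claim.

We can therefore repeatedly replace a highest interior vertex of a path by lower vertices. It follows that a vertex with no lower neighbour is strictly lower than every other vertex. Taking $x$ high in the cusp shows that only the base vertex maps to $\infty$, so $\widehat H=H$. The last assertion follows for generic $x$, and then by continuity.

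In particular, every finite point of $H\infty$ lies in a basic ball. We deduce that
\begin{equation}\label{eq:tube}
\min_k\hh_{p_k}(x)\le\hh_p(x)\qquad(x\in\Lambda(H)\setminus\{p\}).
\end{equation}
It suffices to treat $x\in H\infty$. If \eqref{eq:tube} failed, we could move a minimising $p_k$ to $\infty$. Then $x$ would lie in $B_p$ and in no ball of its staircase. By Lemma~\ref{lem:stair} it would lie in no basic ball, a contradiction.

(2) The group $A$ is cocompact on $\Lambda(H)\setminus\{\infty\}$. By \eqref{eq:tube}, $\langle\gamma\rangle$ is cocompact on $\Lambda(H)\setminus\{p\}$. It is therefore enough to show that the convex hull is covered by the $H$-translates of two horoballs centred at $\infty$ and $p$.

Otherwise, normalise a sequence of hull points escaping from all these horoballs so that the nearest one is at $\infty$ or $p$, and pass to a limit. Using \eqref{eq:tube}, we obtain a limit point $x\ne\infty$ with $\hh_v(x)\ge1$ for all $v\in H\infty\cup Hp$. By \eqref{eq:inside}, a neighbourhood of $x$ misses the small balls. By Lemma~\ref{lem:overlap}, the strip points with $\hh_v(x)=1$ are pairwise neighbours. Together with $\infty$ they form a clique with at most three vertices, and we get the same clique from each of its vertices. At any point near $x$, the lowest vertex of this clique has no lower neighbour. So no point of $H\infty$ is near $x$, a contradiction.

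(3) Let $x\in H\infty$ be finite and in no strip ball. Then $x\in B_p$ for an outer $p$, which we take in row $4$. By \eqref{eq:tube}, $\hh_{p_k}(x)\le\hh_p(x)<1$ for some $|k|\ge2$. On a ball of radius $r$, the function $\psi$ exceeds its central value by at most $\sqrt2\,r$. So \eqref{eq:small} gives $\psi(x)<4.4$ unless $|k|=3$. In that case $\hh_p(x)\le4r_3^2=4/5$. Thus $x$ is within $2/5$ of the centre, and again $\psi(x)<4.4$.

Hence the points of $H\infty$ with $\psi>4.4$ lie in the balls of row $3$. Put $\zeta=e^{i\pi/4}$. Modulo $A$, the only possible limit point with $\psi\ge3+\sqrt2$ is $x_+=X^3(\zeta,1)$, and the points of $H\infty$ near it lie in $B_{\ell\infty}$. Symmetrically, those near $x_-=(-\zeta,1)$ lie in $B_{\ell^{-1}\infty}$. But $\ell x_-=x_+$, and $\ell$ maps the second ball off the first. So neither $x_+$ nor $x_-$ is a limit point, and (3) follows by compactness modulo $A$.
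\end{proof}

\subsection{The fibration}
Killing $A$ maps $H$ onto the infinite dihedral group. Let $H_0$ be the preimage of $\langle\ell^3\rangle$. It has index six.

\begin{prop}\label{prop:fibre}
There is a homomorphism $\phi\colon H_0\to\Z$ that vanishes on the conjugates of $P$ and satisfies $\phi(Q)=\phi(\iota Q\iota)=1$. Its kernel is finitely generated and free, and representatives of its conjugacy classes of conjugates of $P$ form part of a basis.
\end{prop}
\begin{proof}
By Proposition~\ref{prop:H}, $H_0$ is the fundamental group of the following complex. Six tori are joined in a cycle by oriented edges $e_j$. For each three consecutive tori, a $2$-cell runs along $e_j$ and $e_{j+1}$ and back, and picks up one loop $Q_i$ in each torus.

Let $\phi(P)=0$ on every torus. Let $\phi(Q)$ take the values $1,-2,1$ periodically, starting at the torus of $\infty$ and moving towards that of $\ell^{-1}\infty$. Let $\phi(e_j)=10$. Any three consecutive values of $\phi(Q)$ have sum zero, so this defines a homomorphism.

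In the infinite cyclic cover, each $2$-cell contains two lifts of $e_j$ at different heights, and two lifts of $e_{j+1}$ at different, greater heights. So it has a unique top edge and a unique bottom edge. Every lifted edge is the top of one cell and the bottom of one cell. Cancel the cells whose top is at positive height against their top edges, and the other cells against their bottom edges. There remain finitely many cylinders, with core curves $P$, and finitely many edges.
\end{proof}

Thus $H_0$ is torsion-free. By Lemma~\ref{lem:conn}, the complement of $\Lambda:=\Lambda(H)$ is connected.

\section{Thin networks}\label{sec:network}

\subsection{A parabolic chain of copies}
Put
\[
T=T_{(2\zeta,4)},\qquad\tau=\iota T,\qquad \cB^-=\{\psi<-\sqrt2\},\qquad \cB^+=\iota\{\psi>\sqrt2\}.
\]
Since $\iota=\ell^{-1}X^3$, Proposition~\ref{prop:H}(3) shows that the closures of the \emph{half-cusps} $\cB^\pm$ meet $\Lambda$ only at their cusp points, $\infty$ and $\iota\infty$. Let $\cB^\pm_*$ be the closed half-cusps obtained by moving the bounding planes inwards by $\epsilon/2$ in $\psi$.

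The map $\tau$ preserves the $\R$-circle $\{(x\zeta,x^2)\}$ and acts on it by $x\mapsto-1/(x+2)$. It is therefore a horizontal translation in a chart in which $x_-$ is at infinity. We call this the $\tau$-chart. In it, $\Lambda$ is compact. Moreover $\tau(S^3\setminus\overline{\cB^-})=\cB^+$. It follows that $\tau^j\Lambda\subset\cB^+$ for $j\ge2$, so these copies miss $\Lambda$.

For a Heisenberg translation $n$ near $T$, the copies $\Lambda$ and $\iota n\Lambda$ meet only at $\iota\infty$. They are separated by $\partial\cB^+$. We call $\iota n$ a \emph{step} if $\psi(n)$ is rational.

\begin{lemma}\label{lem:steps}
There is $m$ such that, for every neighbourhood of $T$, the products of $m$ steps with $n$ in that neighbourhood contain a neighbourhood of $\tau^m$.
\end{lemma}
\begin{proof}
Without the rationality condition, the product of three factors is a submersion at $(T,T,T)$. Indeed, the annihilator of its differential for the Killing form consists of the elements of $\mathfrak g$ fixing three points of an $\R$-circle, and so is zero.

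Let $\mathfrak a$ be the algebra of translations with $\psi=0$. Varying the $j$th factor in these directions keeps it a step, and moves the product in the directions $\operatorname{Ad}(\iota n_1\cdots\iota n_j)\mathfrak a$. Since $\mathfrak g$ is simple, a suitable choice of three further steps increases the span of these subspaces whenever it is proper. So products of $24$ steps contain open sets arbitrarily near $\tau^{24}$. Products of three steps are dense in a neighbourhood of $\tau^3$. Multiplying gives the assertion with $m=27$.
\end{proof}

Apply Section~\ref{sec:setup} with $\tau^m$ in place of $\tau$, and with $\cS$ a compact neighbourhood of $\Lambda\cup\dots\cup\tau^m\Lambda$ in the $\tau$-chart. If the steps are close enough to $\tau$, a separated chain then gives a sequence of copies of $\Lambda$ in which only consecutive copies meet.

\subsection{The tree of copies}
Let $K$ and $W$ be as in Theorem~\ref{thm:C}. Place one copy of $\Lambda$, the \emph{hub}, in a small ball in $\widetilde W$, and work in its frame. For each free generator $k$ of $K$ choose $h_k,h'_k\in H_0$ such that all the sets $h_k\cB^+_*$ and $h'_k\cB^-_*$ are disjoint and lie in this ball. High powers of loxodromic elements with distinct attracting points will do.

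Start a taper at the frame $h_k$, and a reverse taper at $h'_k$. The set $\cB^+$ is invariant under the dilations fixing $\iota\infty$ and $x_-$. In the $\tau$-chart it thus contains a cone about the forward ray. So, for $\kappa$ near $1$, the copies after the hub lie in $h_k\overline{\cB^+}$, as does the ray beyond the tip. The same holds for the reverse tapers.

Each half-cusp has a collar in $S^3\setminus\Lambda$, so the complement of the hub and these half-cusps is connected. We may therefore join the tip belonging to $h_k$ to the $k$-translate of the tip belonging to $h'_k$, by arcs that project to disjoint embedded Legendrian arcs in $W$. Lemma~\ref{lem:steer} now gives a $K$-invariant family of copies $\Lambda_v\subset\operatorname{int}\widetilde W$, indexed by the vertices of a tree $\mathbb T$ with finite quotient.

Copies at nonadjacent vertices are disjoint. For an edge $e=vv'$, the two copies share one cusp point and are separated by the boundary of a half-cusp. Let $\cB_{v,e}$ be the enlarged closed half-cusp of $v$ at this point, a translate of $\cB_*^\pm$. It contains the side of $v'$ with a collar.

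Choose equivariant open neighbourhoods $O_v$ of $\Lambda_v$ in $\operatorname{int}\widetilde W$, with disjoint closures for nonadjacent vertices. Put
\[
C_v=S^3\setminus O_v,\qquad U_v=O_v\setminus\bigcup_e\cB_{v,e},\qquad U_e=O_v\cap O_{v'}\quad(e=vv').
\]

\begin{lemma}\label{lem:deep}
There are finite-index subgroups $\Gamma_v$ of the corresponding conjugates of $H_0$, chosen equivariantly, with the following properties. The two cusp subgroups at an edge $e$ are the same group $A_e$, and the two homomorphisms $\phi$ agree on it. With $e,e'$ running over the edges at $v$, and $h\in\Gamma_v$:
\begin{enumerate}
\item[\textup{(a)}] if $h\in A_e\setminus\{1\}$, then $hC_v\subset U_e$;
\item[\textup{(b)}] if $h\notin\bigcup A_{e}$, then $hC_v\subset U_v$;
\item[\textup{(c)}] if $h\cB_{v,e}$ meets $\cB_{v,e'}$, then $h\in A_{e'}A_e$; if it meets $C_v$, then $h\in A_e$.
\end{enumerate}
\end{lemma}
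\begin{proof}
Work in the frame of $v$, and let $q$ be sufficiently divisible. Let $\Gamma_v$ be generated by
\[
\{h\in H_0:h\equiv1\bmod q^2,\ q^2\mid\phi(h)\}
\]
and the conjugates of $P^{q/4}$ at the cusps of the edges at $v$. Every element of $\Gamma_v$ is congruent to $1$ modulo $q$ and has $\phi$ divisible by $q^2$. So each of these cusp groups is the corresponding conjugate of $\langle Q^{q^2},P^{q/4}\rangle$. Since $nQn^{-1}=QP^{\pm\psi(n)}$ with $\psi(n)$ rational, the groups and the homomorphisms match across every edge.

Write $\bar A_e$ for the full cusp group in $H_0$. Modulo $\bar A_e$, the set $\cB_{v,e}$ is the union of a compact subset of $\Omega(H)$ and a part lying outside all basic balls of that cusp. A compact subset of $\Omega(H)$ meets only finitely many Ford cells. Hence only finitely many double cosets $\bar A_{e'}g\bar A_e$ move $\cB_{v,e}$ to meet $\cB_{v,e'}$. Likewise only finitely many cosets move it to meet $C_v$, and only finitely many elements move $C_v$ to meet itself.

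The sets $\bar A_e$ and $\bar A_{e'}\bar A_e$ are closed in the congruence topology. For the product this follows because factorisation into two opposite unipotent groups is unique and rational. So for suitable $q$ the group $\Gamma_v$ avoids all the nontrivial cosets just listed, and (a) holds as well.

It remains to treat $h=a'a\in\Gamma_v$ with $a'\in\bar A_{e'}$, $a\in\bar A_e$ and $e\ne e'$. At the hub the half-cusps are disjoint, so nothing is needed. At any other vertex we may take $a'$ upper and $a$ lower triangular. The last column of $h$ is then that of $a'=Q^jP^l$. All generators of $\Gamma_v$ have $(2,3)$-entry divisible by $q^2$, so $q^2\mid j$. Since $h\equiv1\bmod q$, also $q\mid4l$. Thus $a'\in A_{e'}$ and $a\in A_e$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:C}]
Let $\Gamma$ be the amalgam of the groups $\Gamma_v$ over $\mathbb T$, and let $E=\Gamma\rtimes K$.

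(1) Write $f\in\Gamma\setminus\{1\}$ as a shortest product $h_1\cdots h_r$ of elements of vertex groups. Among these choose one with as many \emph{cusp letters}, meaning elements of edge groups, as possible. Put $U(h)=U_e$ for $h\in A_e$, and $U(h)=U_v$ for any other $h\in\Gamma_v$. For consecutive letters there are two cases.

\emph{Distant case.} They lie in $\Gamma_v$ and $\Gamma_{v'}$ with $v,v'$ distinct and nonadjacent. Then $U(h_{i+1})\subset O_{v'}\subset C_v$.

\emph{Adjacent case.} Neither is a cusp letter, and $v,v'$ are joined by an edge $e$. Then $U(h_{i+1})\subset\cB_{v,e}$. Moreover $h_i\notin A_{e'}A_e$, since otherwise moving the second factor into $h_{i+1}$ would create another cusp letter.

In both cases Lemma~\ref{lem:deep} gives $h_iU(h_{i+1})\subset U(h_i)$. The same holds for the inverse word. Hence $f$ maps the complement of $\bigcup O_v$ into $\bigcup O_v$. So $E$ embeds discretely in $G$, and (1) holds.

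(2) Fix $x\in\Omega(K)\setminus\widetilde W$. In the frame $h_1\cdots h_i$, the geodesic from $x$ to $fx$ joins $U(h_i^{-1})$ to $U(h_{i+1})$. In the distant case these sets are uniformly separated in the frames of both $v$ and $v'$. So the geodesic passes within bounded distance of both frames, and these are near the convex hull of $\Lambda(K)$.

In the adjacent case, send the common cusp to infinity. The endpoints lie on opposite sides of a vertical plane, at a definite distance from it. Both limit sets are at bounded Hausdorff distance from this plane. So the top of the geodesic is within bounded distance of both convex hulls.

We obtain a sequence of points on the geodesic, from near a base point $o$ to near $fo$, in which any two consecutive points are uniformly near a common translate of the hull of $\Lambda(K)$ or of some $\Lambda_v$. By convexity the segment between them is too. Thus the convex hull of $\Lambda(E)=\Lambda(\Gamma)$ lies within bounded distance of these hulls; see \cite{Bow}. Proposition~\ref{prop:H}(2) and Lemma~\ref{lem:conn} give (2).

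(3) The homomorphisms $\phi$ on $K$ and on the $\Gamma_v$ combine to one on $E$. It is nonzero on every edge group. So its kernel is the fundamental group of a finite graph of groups. The vertex groups have finite index in the fibre of Proposition~\ref{prop:fibre}, and the edge groups are their maximal cyclic subgroups at the attached cusps. These cusps are inequivalent by Lemma~\ref{lem:deep}(c). By Kurosh's theorem, the generators of the edge groups at a vertex form part of a basis. Hence the kernel is finitely generated and free.
\end{proof}

\section{The mirror and the thread}\label{sec:thread}

\subsection{The Schottky group}
From now on $\tau=T_{(1,1)}$. Let $D$ be the closed Cygan ball of radius $1/4$ about the origin. Let $\sigma_*$ be the reflection in the chain $|z|=1/10$, $\Im w=0$. It preserves the shell $\Delta=D\cap\sigma_*D$. Put $t=\sigma_*\tau$.

Choose $o\in\operatorname{int}\Delta$ off the mirror, and an arc $\alpha$ from $\sigma_*o$ to $\tau o$ that avoids the inner balls of the shells and the other translates of $D$. We require $\alpha$ to project to an embedded nonsingular loop modulo $\langle\sigma_*,\tau\rangle$. Then $\beta=\sigma_*\alpha$ joins $o$ to $to$.

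Fix two points $y^\pm$ on the mirror, with small neighbourhoods $U^\pm$. For $y\in U^-$ and $y'\in U^+$, let $\sigma(y,y')$ be the reflection in the chain through $y$ and $y'$. These reflections fill a neighbourhood of $\sigma_*$ in its conjugacy class.

Choose pairs $(y_k^-,y_k^+)$, $1\le k\le r$, that are $\delta$-dense in $U^-\times U^+$ and in general position. Choose a tree $\mathcal T\subset\Delta$ joining $o$ to all the points $y_k^\pm$ and ending there in short arcs of $\R$-circles. Apart from a fixed initial segment at $o$, we keep it at a definite distance from $\beta$, $t^{-1}\beta$ and their $\sigma_*$-images. A reflection fixing $y_k^\pm$ acts there to first order as $z\mapsto-z$. So by general position we may require
\begin{equation}\label{eq:genpos}
\mathcal T\cap\sigma(y_j^-,y_k^+)\mathcal T=\{y_j^-,y_k^+\}\qquad\text{for all }j,k.
\end{equation}

Choose frames $a_k^+$ and $a_k^-$ that take the positive real axis, near $0$ and near $\infty$ respectively, to the ends of $\mathcal T$ at $y_k^+$ and $y_k^-$. For very small $\lambda$ put
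\[
t_k=a_k^+\delta_\lambda(a_k^-)^{-1},\qquad K=\langle t,t_1,\dots,t_r\rangle,\qquad\phi(t)=\phi(t_k)=1,\qquad K_0=\ker\phi.
\]
The element $t_k$ pairs two \emph{portal balls} $D_k^\pm$ about $y_k^\pm$, of radius about $\sqrt\lambda$. The element $t$ pairs $\tau^{-1}D$ with the inner ball of $\Delta$. So $K$ is a Schottky group. The arc $\beta$ and the tree $\mathcal T$, cut off at the portal spheres, project to an embedded graph in $\Omega(K)/K$ that carries $K$.

Let $W\subset\operatorname{int}W'$ be two thin closed regular neighbourhoods of this graph. Cut $\widetilde W$ at the portal spheres and in the middle of $\alpha$, to get a compact fundamental piece $\widehat W$.

\subsection{The cells}
For a sequence $\omega=(k_n)_{n\in\Z}$ of symbols define limit points of $K$ by
\[
\xi_n^+=\lim_{j\to\infty}t_{k_n}\cdots t_{k_{n+j}}o,\qquad
\xi_n^-=\lim_{j\to\infty}t_{k_{n-1}}^{-1}\cdots t_{k_{n-j}}^{-1}o.
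\]
They are within $O(\lambda)$ of $y^+_{k_n}$ and $y^-_{k_{n-1}}$. Put
\[
\sigma_n=\sigma(\xi_n^-,\xi_n^+),\qquad g_0=1,\qquad g_{n+1}=g_n\sigma_nt,\qquad M=\langle K_0,\sigma_0\rangle.
\]
Then $\sigma_n=t_{k_n}\sigma_{n+1}t_{k_n}^{-1}$, and by induction $g_n\in Mt^n$. Each move $\sigma_nt$ is close to $\tau$. The group $M$ is generated by the elements
\begin{equation}\label{eq:gens}
g_n\sigma_ng_n^{-1},\qquad g_nt_kg_{n+1}^{-1}.
\end{equation}
Indeed, $g_ntg_{n+1}^{-1}$ is the first of these, so they generate $K_0$. These statements also hold formally in $K*\Z/2$. We call $g_nD$ the $n$th \emph{cell}. For a finite interval $I$, let $M_I$ be generated by the elements \eqref{eq:gens} involving only cells in $I$, and put $\cY_I=\Omega(M_I)/M_I$.

Suppose first that the cells are disjoint, and that the arcs $g_n\sigma_n\beta$ joining consecutive cells meet no other cells or arcs. We build $\cY_I$ one cell at a time. Taking a free product replaces the cell by its shell modulo the reflection. We then pair the portals of consecutive cells. The balls $D^+_{k_n}$ and $D^-_{k_n}$ are adjusted slightly so as to be invariant under $\sigma_n$ and $\sigma_{n+1}$. The other portal balls miss their reflected images. So $M_I$ is convex cocompact. Its only relations say that the reflections are involutions and that consecutive ones are conjugate through the portal $k_n$. In particular, $M\cong K_0*\Z/2$.

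The cyclic cover of our graph embeds in the regular part of this quotient. To see this, use \eqref{eq:genpos} away from the two points fixed by the reflection. Near those points we have $|\xi_n^\pm-y^\pm_k|=O(\lambda)$ in the Cygan metric, while the graph is cut off at radius $\sqrt\lambda$. So there the reflection takes the positive real axis close to the negative one. By compactness of the space of sequences, we may choose $W'$ so thin that $\widetilde{W}'/K_0$ embeds as well, for every such $\omega$. Its $n$th piece is represented by $g_n\widehat W'$. We call this description the \emph{local model}.

\subsection{Prescribing the thread}
Group the cells into blocks of four. Choose a compact set $\cS$ containing, with a margin, the cells and connecting tubes of a block in its own frame. We use chains with $\tau^4$ in place of $\tau$.

\begin{lemma}\label{lem:track}
Given $\varepsilon>0$, one can choose a neighbourhood $V$ of $\tau^4$, and then $\delta$ and $\lambda$, so that the following holds. For every $V$-chain $(\bar g_i)_{i\ge0}$ with $\bar g_0=1$, there is a sequence $\omega$ such that $\bar g_i^{-1}g_{4i}$ is within $\varepsilon$ of $1$ for all $i\ge0$. The symbols with $n<4i$ depend only on $\bar g_0,\dots,\bar g_i$, and the cells with $n<0$ follow a reverse taper.
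\end{lemma}
\begin{proof}
The map $(\sigma,\sigma',\sigma'')\mapsto\sigma_*t\,\sigma t\,\sigma't\,\sigma''t$ is a submersion at $(\sigma_*,\sigma_*,\sigma_*)$. The annihilator of its differential centralises $\tau^j\sigma_*\tau^{-j}$ for $j=1,2,3$. It is zero because the three polar vectors are independent and pairwise nonorthogonal.

The pair $(y^-_{k_{n-1}},y^+_{k_n})$ can be prescribed within $\delta$, independently for different $n$. Take the first pair of each block near $(y^-,y^+)$. The four symbols of a block then realise any move in a fixed neighbourhood of $\tau^4$, with error $O(\delta+\lambda)$. Shrink $V$ and $\varepsilon$ so that all the moves needed below lie in this neighbourhood.

For $n<0$, repeat one block approximating the move of a reverse taper. This move is loxodromic, and $\cS$ avoids its fixed points. So every chain with moves sufficiently near it is separated, converges, and stays close to that taper.

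For $i\ge0$, having chosen the symbols with $n<4i$, compute $g_{4i}$ using a default symbol for the rest. Choose the next block to approximate $g_{4i}^{-1}\bar g_{i+1}$. Changing the symbols from index $n$ onwards changes $\sigma_{n-j}$ by $O((C\lambda)^j)$. It therefore changes $g_n$, in a left-invariant metric, by $O(\lambda)$. So the error at every block is $O(\delta+\lambda)$, and errors do not accumulate.
\end{proof}

We take $U^\pm$ and $\varepsilon$ so small that nearby cells are always arranged as in the local model, and that each block lies in its planned support $\bar g_i\cS$. We call $(\bar g_i)$ the \emph{plan}. All our plans end in a taper.

\subsection{Good position}
Later parts of the thread will enter the cells and portals of earlier parts. We keep track of this in the quotient. Let $Z$ be a closed subset of $\widetilde W/K_0$, and let $Z_I$ be its part in the pieces indexed by $I$. The \emph{remainder} $R_I$ is the closure of the union of the following sets: the cells outside $I$, the tubes of $W'$ joining them, the pieces of $W'$ in the two end cells of $I$, and the portal balls of those end cells that are not yet paired.

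\begin{defn}
The thread is in \emph{good position over $I$} if $M_I$ is convex cocompact with the presentation above, $Z_I\cup R_I$ lies in $\Omega(M_I)$, and it maps to $\cY_I$ with no identifications other than those of the local model.
\end{defn}

The Klein--Maskit operations that add the next cell take place inside $R_I$. So good position over $I$ implies good position over every larger interval. They also give the following property, with a compact neighbourhood of $\widehat W$ in $\widetilde W'$ that does not depend on $n$.
\begin{enumerate}
\item[(S)] When cell $n$ is added, the $g_n$-image of this neighbourhood meets no translate of a piece of $Z$ added so far, except within the same lift of $W$.
\end{enumerate}

\begin{lemma}\label{lem:exhaust}
In good position, $\Omega(M)/M$ is the increasing union of the sets $\cY_I\setminus R_I$. It is connected, and $Z$ is a closed subset of it.
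\end{lemma}
\begin{proof}
The combination theorems embed $\cY_I\setminus R_I$, which is connected, in $\Omega(M)/M$. Suppose $\xi\in\Omega(M)$ lay in a translate of $R_I$ for all large $I$. Fix $\eta\in\Omega(M)$ over one of these embedded sets. Far along either taper the picture is the local model. So, in the frame of an end cell, the $M_I$-orbit of $\eta$ keeps a definite distance from the adjacent part of $R_I$. Lemma~\ref{lem:frames}, with $\Lambda_0=\Lambda(K)$, then gives a bounded family of frames belonging to infinitely many different cells. This is impossible, because these frames carry a fixed ball in $\widehat W$ to pairwise disjoint sets.
\end{proof}

\section{The surface and the proof of the main theorems}\label{sec:final}

Apply Theorem~\ref{thm:C} to $K$, $\phi$ and $W$. We obtain $N$, with free basis $x_1,\dots,x_l$. It contains $K_0$, is normalised by $t$, and has connected domain of discontinuity $\Omega(N)=\Omega(E)$. Start with the plan consisting of a single taper, and let $\omega^0$ be its sequence. Its cells are disjoint, so the whole of $\widetilde W'/K_0$ embeds.

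\subsection{A handle containing the reflection}
Choose a small ball $B_0$ that embeds in $\Omega(M)/M$ and misses $W'$. Choose Schottky generators $a,b$ with trivial common centraliser, whose four balls lie in $B_0$. Replace $M$ by $M*\langle a,b\rangle$, and likewise $M_I$ for large $I$. Put
\[
u=\sigma_0[a,b],\qquad C=K_0*\langle u\rangle.
\]
The element $u$ maps the exterior of $B_0$ into $\sigma_0B_0$. By Theorem~\ref{thm:C}(1), these two balls embed disjointly modulo $N$. So $N_1=N*\langle u\rangle$ is discrete, and $\Omega(N_1)$ is connected.

Attach to $\widetilde W/K_0$ a thin $1$-handle representing $u$, embedded in $\Omega(M)/M$. This gives a noncompact handlebody $W^+$ that carries $C$ and also embeds in $\Omega(C)/C$. We count the handle as part of the zeroth piece. The complement $\cO_0\subset\Omega(C)$ of the preimage of $W^+$ is precisely invariant under $C$ in $N_1$.

From now on $u$ is fixed. The commutator map is a submersion at $(a,b)$. So for $\omega$ near $\omega^0$ we can choose $a,b$ continuously so that $\sigma_0[a,b]=u$ still holds.

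\subsection{The necklace}
In the real hyperbolic plane bounded by the real axis, consider the geodesics of radius $1/\sqrt2$ centred at the integers. Consecutive ones are orthogonal, and the others have disjoint closures. Let $I_j=\tau^jI_0\tau^{-j}$ be the reflections in their complexifications. Let $D_j\subset S^3$ be the open ball that projects orthogonally to the $j$th half-disc. Then
\begin{equation}\label{eq:neck}
I_j(S^3\setminus\overline D_j)=D_j,\qquad I_{j\pm1}D_j=D_j,\qquad\overline D_j\cap\overline D_k=\emptyset\quad(|j-k|\ge2).
\end{equation}

We may replace each move $\tau$ by $\tau z$, with $z$ near $1$ in the centraliser of $I_0$. Consecutive reflections still commute. Any three consecutive polar vectors still have a real Gram matrix, so $D_j$ can be defined using a nearby real plane. Thus \eqref{eq:neck} persists for bounded $|j-k|$. A sufficiently long product of these moves is a submersion: the annihilator of its differential centralises the products $I_jI_k$, which generate an irreducible group. So Lemma~\ref{lem:steer} applies to blocks of moves.

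Choose an embedded Legendrian loop in $\Omega(N_1)/N_1$ representing
\[
\varpi=x_1^2\cdots x_l^2u.
\]
It can avoid the closure of $\cO_0$, since a collar of $\partial W^+$ is connected and carries $C$. Place a closed necklace along it, with $I_{j+k}=\varpi I_j\varpi^{-1}$ for some $k$. By \eqref{eq:neck} and Tits' ping-pong argument, the $N_1$-conjugates of the $I_j$ generate a right-angled Coxeter group $\mathcal C$. It moves the common exterior $\mathcal E\subset\Omega(N_1)$ of their balls off itself. Hence $\Gamma_1=\mathcal C\rtimes N_1$ is discrete, and $\cO_0$ is precisely invariant under $C$ in $\Gamma_1$.

\begin{lemma}\label{lem:Yconn}
The quotient $\Omega(\Gamma_1)/\Gamma_1$ is connected.
\end{lemma}
\begin{proof}
Consecutive closed balls meet in a ball. This holds in the model and persists because their boundaries cross transversally. So the necklace has vanishing $H^2$, and $\mathcal E/N_1$ is connected.

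It remains to see that $\mathcal C\mathcal E$ is dense. Otherwise some $\xi\in\Omega(\Gamma_1)$ can be reflected out of balls indefinitely. Fix $\eta\in\mathcal E$. No three reflections commute pairwise. So infinitely often the images of $\xi$ and $\eta$ lie in disjoint balls, and these are uniformly separated in the frame of either ball. Lemma~\ref{lem:frames} then contradicts the discreteness of $\Gamma_1$.
\end{proof}

\subsection{An exact trapping region}
The closure of $\cO_0/C$ is properly embedded in $\Omega(\Gamma_1)/\Gamma_1$, because outside a compact set everything is periodic. Triangulate the quotient so that this closure and the singular set are subcomplexes. By Lemma~\ref{lem:Yconn}, we can attach each remaining open $3$-simplex through one open face, along a forest rooted at $\partial W^+$. Lifting gives a $C$-invariant open set $\cO\supset\cO_0$ that satisfies (F1). Put
\[
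\cZ=\Omega(C)\setminus\cO,\qquad Z=\cZ/C\subset W^+.
\]
These sets are now fixed. Every piece of $Z$ has nonempty interior, since translates of $\cO$ accumulate at the hubs.

Every component of $W^+\setminus Z$ meets $\partial W^+$, and $W^+$ retracts properly to a graph. With coefficients $\Z/2$, the exact sequence
\[
H^2_c(W^+)\longrightarrow H^2_c(Z)\longrightarrow H^3_c(W^+\setminus Z)
\]
gives $H^2_c(Z)=0$. By duality, $Z$ does not separate any connected $3$-manifold in which it is embedded as a closed set.

\subsection{Filling the sphere}

\begin{prop}\label{prop:fill}
There is a sequence $\omega$ for which $\Gamma_2=M$ satisfies \textup{(F2)} and \textup{(F3)}.
\end{prop}
\begin{proof}
Enumerate a countable base of balls $B_1,B_2,\dots$ in $S^3$. Suppose we have a plan ending in a taper, whose thread is in good position. We show that it can be changed arbitrarily far along the taper, keeping good position, so that $B_i$ meets $M\cZ^\circ$.

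If this already holds, change nothing. Otherwise $B_i$ contains a point of $\Omega(M)\setminus M\cZ$. A short segment of the axis beyond the tip also lies in this set. By Lemma~\ref{lem:exhaust} and the nonseparation of $Z$, we can continue this segment to an embedded Legendrian arc in $\Omega(M)/M$ that avoids $Z$ and the singular set and ends over $B_i$. Choose $I$ so large that the arc lies in $\cY_I$ and meets $R_I$ only at the tip.

Apply Lemma~\ref{lem:steer} in $\cY_I$. Keep a very long part of the old taper, follow the arc, and finish with a new taper over $B_i$. Let $\omega'$ be the sequence given by Lemma~\ref{lem:track}. It agrees with $\omega$ on as long a range as we wish. So $M_I$, the reverse taper and the retained part of the forward taper change arbitrarily little. The rest of the new thread lies in the planned supports, within a fixed thin neighbourhood of the arc and the tip. By stability and separation of the plan, the new thread is in good position over $I$. Its last cells give points of $M\cZ^\circ$ in $B_i$.

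After each stage, enlarge $I$ so that it contains $[-i,i]$ and the cell witnessing the visit to $B_i$. Consider the conditions that $M_I$ is faithful and convex cocompact, that $Z_I$ embeds, that (S) holds for its cells, and that $B_1,\dots,B_i$ are visited. By stability these are open conditions on $\omega$. So they hold for every sequence that agrees with the present one on a sufficiently long range. We keep that range fixed at all later stages.

The limiting sequence satisfies all these conditions. Any coincidence between two translates of $\cZ$ would already occur in some $M_I$, so (F2) holds. For (F3), let $x\in\cZ$ and $y\in s\cZ$ with $s\notin C$. Apply (S) to whichever of the two pieces containing them was added later. Its frame lies in $C\langle t\rangle$ or $sC\langle t\rangle$, and in that frame the two points are a uniform distance apart. The finitely many initial pieces only affect the constant.
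\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:A}]
The group $N$ contains parabolic elements and $C$ does not, so $N$ is not conjugate into $C$. By Theorem~\ref{thm:crit} and Proposition~\ref{prop:fill}, the group $F=\Gamma_1*_CM$ is discrete with limit set $S^3$. Since $M=K_0*\langle\sigma_0\rangle*\langle a,b\rangle$ and $C=K_0*\langle\sigma_0[a,b]\rangle$, it has the presentation
\[
F=\bigl\langle x_1,\dots,x_l,\sigma_0,a,b,I_j\ \bigm|\ \sigma_0^2,\ I_j^2,\ (I_jI_{j+1})^2,\ I_{j+k}=\varpi I_j\varpi^{-1}\bigr\rangle,
\]
where $\varpi=x_1^2\cdots x_l^2\sigma_0[a,b]$. This is the fundamental group of a compact hyperbolic $2$-orbifold with one cone point and one mirrored boundary circle with $k$ right-angled corners. It has a finite-index subgroup that is the fundamental group of a closed orientable surface. This subgroup has the same limit set.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:B}]
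Omit the handle and the necklace. Take $\Gamma_1=N$, $C=K_0$, $M=K_0*\langle\sigma_0\rangle$ and $W^+=\widetilde W/K_0$. Theorem~\ref{thm:C}(2) replaces Lemma~\ref{lem:Yconn}, and the rest of the proof is unchanged. It shows that $N*_{K_0}M=N*\langle\sigma_0\rangle$ is discrete with limit set $S^3$.
\end{proof}

\begin{thebibliography}{GoP3}
\bibitem[BC]{BC} M. Baker and D. Cooper, \emph{A combination theorem for convex hyperbolic manifolds, with applications to surfaces in 3-manifolds}, J. Topol. 1 (2008).
\bibitem[Bel]{Bel} I. Belegradek, \emph{Pinching surface groups in complex hyperbolic plane}, arXiv:math/0109169.
\bibitem[Bow]{Bow} B. Bowditch, \emph{Geometrical finiteness with variable negative curvature}, Duke Math. J. 77 (1995).
\bibitem[Br]{Br} K. Brown, \emph{Trees, valuations, and the Bieri--Neumann--Strebel invariant}, Invent. Math. 90 (1987).
\bibitem[CT]{CT} J. Cannon and W. Thurston, \emph{Group invariant Peano curves}, Geom. Topol. 11 (2007).
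\bibitem[DG]{DG} F. Dutenhefner and N. Gusevskii, \emph{Complex hyperbolic Kleinian groups with limit set a wild knot}, Topology 43 (2004).
\bibitem[G]{G} W. Goldman, \emph{Complex Hyperbolic Geometry}, Oxford University Press, 1999.
\bibitem[GKL]{GKL} W. Goldman, M. Kapovich and B. Leeb, \emph{Complex hyperbolic manifolds homotopy equivalent to a Riemann surface}, Comm. Anal. Geom. 9 (2001).
\bibitem[GP]{GP} W. Goldman and J. Parker, \emph{Complex hyperbolic ideal triangle groups}, J. Reine Angew. Math. 425 (1992).
\bibitem[GoP1]{GoP1} K. Gongopadhyay and A. Pratoussevitch, \emph{A short proof of the Goldman--Parker conjecture}, preprint, November 2026.
\bibitem[GoP2]{GoP2} K. Gongopadhyay and A. Pratoussevitch, \emph{Schwartz's conjecture for $(n,\infty,\infty)$ complex hyperbolic triangle groups}, arXiv:2612.22125.
\bibitem[GoP3]{GoP3} K. Gongopadhyay and A. Pratoussevitch, \emph{Simple closed curves and discrete embeddings of ultra-parallel complex hyperbolic triangle groups}, arXiv:2612.40358.
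\bibitem[GW]{GW} O. Guichard and A. Wienhard, \emph{Anosov representations: domains of discontinuity and applications}, Invent. Math. 190 (2012).
\bibitem[K1]{K1} M. Kapovich, \emph{On normal subgroups in the fundamental groups of complex surfaces}, arXiv:math/9808085.
\bibitem[K2]{K2} M. Kapovich, \emph{Lectures on complex hyperbolic Kleinian groups}, arXiv:1911.12806.
\bibitem[M]{Maskit} B. Maskit, \emph{Kleinian Groups}, Springer, 1988.
\bibitem[NR]{NR} T. Napier and M. Ramachandran, \emph{Structure theorems for complete K\"ahler manifolds and applications to bundles of Lefschetz type}, Geom. Funct. Anal. 5 (1995).
\bibitem[S]{S-Ann} R. E. Schwartz, \emph{Ideal triangle groups, dented tori, and numerical analysis}, Ann. of Math. 153 (2001).
\bibitem[W]{W} P. Will, \emph{Bending Fuchsian representations of fundamental groups of cusped surfaces in $PU(2,1)$}, J. Differential Geom. 90 (2012).
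\end{thebibliography}

\end{document}
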